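\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Constant tensors and stability of instanton bundles]{Constant tensors and the\\ stability of instanton bundles}
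\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1986, Okonek and Spindler introduced instanton bundles of rank $2n$ on $\PP^{2n+1}$. Ancona and Ottaviani proved that these bundles are stable when $n=2$, and when they are special and symplectic. We show that every instanton bundle is stable, for all $n$, for every charge, and in every characteristic. The proof uses exterior powers of a two-term complex of constant rank to lift both the determinant of a destabilizing subsheaf and its Pl\"ucker relations to constant tensors. The same argument applies to monads of arbitrary degrees on varieties with cyclic Picard group. It also shows that instanton bundles remain stable under Frobenius pullback and, for $n\geq 2$, on every smooth hypersurface of degree at least two.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Vector bundles of small rank on projective space are scarce, and one of the few large families comes from gauge theory. Atiyah, Drinfeld, Hitchin and Manin described Yang--Mills instantons on the four-sphere by three-term complexes of linear forms on $\PP^3$ \cite{ADHM}. Their construction extends to quaternionic projective spaces \cite{MCS}, and the algebraic theory of the corresponding bundles on $\PP^{2n+1}$ begins with Okonek and Spindler \cite{OS}. For $n,k\geq 1$, an \defi{instanton bundle of charge $k$} on $\PP^{2n+1}$ is the cohomology $E=\ker(\beta)/\operatorname{im}(\alpha)$ of a complex
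\begin{equation}\label{eq:instanton}
 0 \lra A\oo\OO(-1) \overset{\alpha}{\lra} B\oo\OO \overset{\beta}{\lra} C\oo\OO(1) \lra 0,
\end{equation}
where $A,B,C$ are vector spaces of dimensions $k$, $2n+2k$, $k$, and where $\alpha$ is injective and $\beta$ is surjective on every fiber. Such a complex is called a \defi{monad}. The bundle $E$ has rank $2n$ and $c_1(E)=0$, and by \cite{floystad} no smaller rank can be obtained from a monad of this shape. A basic question about these bundles is whether they are all \defi{stable}, that is, whether $c_1(\mc F)<0$ for every subsheaf $\mc F\subset E$ with $0<\rk(\mc F)<2n$.

For $n=1$ the answer is classical, since stability amounts to $H^0(E)=0$. Ancona and Ottaviani \cite{AO} proved that instanton bundles are always simple, that they are stable when $n=2$, and that the special symplectic instanton bundles studied by Spindler and Trautmann \cite{ST} are stable for all $n$. Semistability is known in general \cite{jardim,JMR}. The stability of an arbitrary instanton bundle is often referred to as the conjecture of Ancona and Ottaviani, and to our knowledge it has remained open for every $n\geq 3$, even for symplectic bundles (see \cite{jardim,JMR,CHMS} for background). Our main result confirms it.

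\begin{theorem}\label{thm:main}
Over any algebraically closed field, and for all $n,k\geq 1$, every instanton bundle of charge $k$ on $\PP^{2n+1}$ is stable.
\end{theorem}

The definition of an instanton bundle sometimes requires a symplectic form on $E$, or a line on which $E$ is trivial. We use neither. Over $\CC$, Theorem~\ref{thm:main} implies that every instanton bundle defines a point of the moduli space of stable bundles, and that it admits a Hermite--Einstein metric by \cite{UY}.

The usual way to prove stability on projective space is Hoppe's criterion \cite{hoppe}. A subsheaf of rank $q$ with $c_1\geq 0$ produces a section of $\bw^qE$, so one tries to show that $H^0(\bw^q E)=0$. This cannot work for all instanton bundles, because a symplectic form gives a non-zero section of every even exterior power. What distinguishes the section coming from a subsheaf is that it is pointwise decomposable. Our proof makes direct use of this quadratic condition.

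Very little about projective space is needed. We call a smooth projective variety $X$ of dimension $N\geq 2$ \defi{cyclic} if $\Pic(X)$ is generated by an ample line bundle $\OO(1)$ and
\begin{equation}\label{eq:kodaira}
 H^i(X,\OO(-t))=0\quad\text{for all }i<N\text{ and }t\geq 1.
\end{equation}
In characteristic zero, \eqref{eq:kodaira} is automatic by Kodaira vanishing. A vector bundle on $X$ is \defi{negative} if it is a direct sum of line bundles $\OO(-t)$ with $t\geq 1$, and \defi{positive} if its dual is negative. We consider monads
\begin{equation}\label{eq:monad}
 0 \lra \mc A \overset{\alpha}{\lra} B\oo\OO_X \overset{\beta}{\lra} \mc C \lra 0,
 \qquad \mc A\neq 0\text{ negative},\quad \mc C\neq 0\text{ positive},
\end{equation}
where again $\alpha$ is injective and $\beta$ is surjective on every fiber.

\begin{theorem}\label{thm:cyclic}
Let $X$ be a cyclic variety of dimension $N$, and let $E$ be the cohomology of a monad \eqref{eq:monad}. Suppose that $c_1(E)=0$ and that $E$ has rank $r\geq 2$.
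\begin{enumerate}
\item[(a)] If $r\leq N-1$, then $E$ is stable.
\item[(b)] If $r\leq 2\lfloor N/2\rfloor+1$, then $E$ is stable if and only if $H^0(E)=H^0(E^\vee)=0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the case $X=\PP^{2n+1}$, $r=2n$ of part (a). The same part applies to the instanton bundles of rank $2n$ on smooth quadrics of dimension $2n+1$ considered in \cite{CMR}. For linear monads on cyclic varieties, Jardim and Mir\'o-Roig \cite{JMR} proved semistability when $c_1(E)=0$ and $r\leq 2N-1$, and stability when $c_1(E)\neq 0$ and $r\leq N$. Theorem~\ref{thm:cyclic} addresses stability in the remaining case $c_1(E)=0$.

We first explain the argument over $\CC$, for a subsheaf $\mc F\subset E$ of rank two with $c_1(\mc F)=0$, where $E$ is an instanton bundle and $n\geq 2$. The bundle $E$ is contained in $\mc Q=\coker(\alpha)$, so $\mc F$ determines a non-zero section $\sigma$ of $\bw^2\mc Q$ with $\sigma\wedge\sigma=0$. The second and fourth exterior powers of the two-term complex $\alpha$ give resolutions
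\begin{gather*}
 0\to \Sym^2A\oo\OO(-2)\to A\oo B\oo\OO(-1)\to \bw^2B\oo\OO\to\bw^2\mc Q\to 0,\\
 0\to \Sym^4A\oo\OO(-4)\to\cdots\to A\oo\bw^3B\oo\OO(-1)\to \bw^4B\oo\OO\to\bw^4\mc Q\to 0,
\end{gather*}
and the line bundles $\OO(-1),\dots,\OO(-4)$ have no cohomology on $\PP^{2n+1}$. The first resolution shows that $\sigma$ comes from a constant tensor $\Omega\in\bw^2B$. The second shows that the equation $\sigma\wedge\sigma=0$ comes from the equation $\Omega\wedge\Omega=0$ in $\bw^4B$. Thus $\Omega=b_1\wedge b_2$, and $b_1,b_2$ define global sections of $E$. This is impossible, because $H^0(E)=0$.

For a subsheaf of rank $q$, the Pl\"ucker relations are tensors of degree $2q$, and the same reasoning applies as long as $2q\leq N$. It gives the following statement, which involves only half of the monad.

\begin{theorem}\label{thm:subsheaves}
Let $X$ be a cyclic variety of dimension $N$, and let
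\begin{equation}\label{eq:steiner}
 0\lra\mc A\overset{\alpha}{\lra} B\oo\OO_X\lra\mc Q\lra 0
\end{equation}
be an exact sequence of vector bundles with $\mc A$ negative. Let $\mc F\subset\mc Q$ be a subsheaf of rank $q\geq 1$.
\begin{enumerate}
\item[(a)] If $q\leq N-1$, then $c_1(\mc F)\leq 0$.
\item[(b)] If $2q\leq N$, $c_1(\mc F)=0$, and $\mc F$ is saturated, then there is a subspace $B_0\subset B$ of dimension $q$ such that $B_0\oo\OO_X$ maps isomorphically onto $\mc F$.
\end{enumerate}
\end{theorem}

Subsheaves of $E$ of large rank are out of reach of part (b), but the duality $\bw^qE\cong\bw^{r-q}E^\vee$ exchanges them for subsheaves of $E^\vee$ of small rank. On $\PP^{2n+1}$ the two ranges together cover all $q$.

The method is taken from the work of Raicu, Sam, Weyman and Yang on powers of binary forms \cite[Sections~3.2 and~4.1]{RSWY}. They form symmetric and exterior powers of a linear map of constant rank on projective space, and use a duality to trade one power for another. When the terms of these complexes lie in the range of Beilinson's theorem \cite{beilinson}, a morphism in the derived category is represented by a map of complexes with constant coefficients. We apply this principle twice, once to a section and once to the equations that it satisfies. Resolutions of exterior powers have long been used to study stability, for instance in \cite{BS,AO,JMR}. In particular, Theorem~\ref{thm:subsheaves}(a) and the vanishing of $H^0(E)$ are essentially known \cite{AO,floystad,JMR}, and we include proofs in order to cover all degrees and characteristics. The new ingredient is the lifting of the Pl\"ucker relations in Theorem~\ref{thm:subsheaves}(b).

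Since Theorem~\ref{thm:cyclic} allows arbitrary degrees, it also applies to pullbacks and restrictions of instanton bundles. No genericity assumption is needed, and no bound depending on the charge.

\begin{theorem}\label{thm:restriction}
Let $E$ be an instanton bundle on $\PP^{2n+1}$.
\begin{enumerate}
\item[(a)] If $f\colon Y\to\PP^{2n+1}$ is a finite surjective morphism from a cyclic variety, then $f^*E$ is stable. In positive characteristic, all Frobenius pullbacks of $E$ are stable.
\item[(b)] If $n\geq 2$, then $E|_Y$ is stable for every smooth hypersurface $Y$ of degree at least two.
\item[(c)] If $H$ is a hyperplane, then $E|_H$ is stable if and only if $H^0(E|_H)=H^0(E^\vee|_H)=0$.
\end{enumerate}
\end{theorem}

The bound on the rank in Theorem~\ref{thm:cyclic}(b) is sharp on $\PP^3$, but we do not know the optimal bound in higher dimension (see Section~\ref{subsec:examples}).

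\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}\label{subsec:notation}

We work over an algebraically closed field $\kk$ of arbitrary characteristic, and $X$ always denotes a cyclic variety of dimension $N\geq 2$. Projective spaces are cyclic. So are smooth complete intersections of dimension at least three, by the Grothendieck--Lefschetz theorem \cite[Expos\'e~XII]{SGA2}. We write $H^i(\mc F)=H^i(X,\mc F)$, and we denote the $i$-th divided power by $D^i$. If $\mc A$ is negative, then so is $D^i\mc A$ for $i\geq 1$, and so is the tensor product of $\mc A$ with a negative or trivial bundle.

For a coherent sheaf $\mc F$, the integer $c_1(\mc F)$ is defined by $\det(\mc F)=\OO(c_1(\mc F))$. A subsheaf $\mc F$ of a vector bundle $\mc V$ is \defi{saturated} if $\mc V/\mc F$ is torsion-free. We use the following standard facts (see \cite[Chapter~2, Section~1]{OSS}).
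\begin{itemize}
\item A torsion-free sheaf is locally free outside a closed subset of codimension at least two. A saturated subsheaf of a vector bundle is reflexive. Maps to a reflexive sheaf extend across closed subsets of codimension at least two.
\item A torsion sheaf has $c_1\geq 0$. Hence stability can be tested on saturated subsheaves, and every coherent sheaf $\mc G$ satisfies $c_1(\mc G^\vee)\geq -c_1(\mc G)$, with equality when $\mc G$ is torsion-free.
\item A subsheaf $\mc F\subset\mc V$ of rank $q$ induces a non-zero map $\det(\mc F)\to\bw^q\mc V$. At the generic point, its image is spanned by the wedge product of a basis of $\mc F$.
\end{itemize}

\subsection{Exterior powers and hypercohomology}\label{subsec:powers}

Given an exact sequence of vector bundles \eqref{eq:steiner}, we regard $\alpha$ as a complex in cohomological degrees $-1$ and $0$. Its $j$-th exterior power $\mc W_j^\bullet$ has terms
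\[
 \mc W_j^{-i}=D^i\mc A\oo\bw^{j-i}B,\qquad 0\leq i\leq j,
\]
and differential induced by $\alpha$ (see \cite{ABW} or \cite[Section~2.4]{weyman}).

\begin{lemma}\label{lem:resolution}
The natural map $\mc W_j^0=\bw^jB\oo\OO_X\to\bw^j\mc Q$ makes $\mc W_j^\bullet$ a resolution of $\bw^j\mc Q$.
\end{lemma}

\begin{proof}
The statement is local, so we may assume that $B\oo\OO_X=\mc A\oplus\mc Q$. Then $\mc W_j^\bullet$ is the direct sum over $0\leq m\leq j$ of the complexes
\[
 \left(D^m\mc A\lra D^{m-1}\mc A\oo\mc A\lra\cdots\lra\bw^m\mc A\right)\oo\bw^{j-m}\mc Q.
\]
For $m\geq 1$ the first factor is dual to a graded piece of the Koszul complex over $\Sym(\mc A^\vee)$, so it is exact. The summand with $m=0$ is $\bw^j\mc Q$.
\end{proof}

The next lemma is the only place where \eqref{eq:kodaira} is used.

\begin{lemma}\label{lem:window}
Consider an exact complex of sheaves on $X$
\[
 0\lra\mc P^{-\ell}\lra\cdots\lra\mc P^{-1}\lra\mc P^0\lra\mc G\lra 0,
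\]
where $\mc P^{-i}$ is negative for $1\leq i\leq\ell$. The map $H^0(\mc P^0)\to H^0(\mc G)$ is injective if $\ell\leq N$, and it is bijective if $\ell\leq N-1$.
\end{lemma}

\begin{proof}
For $i\geq 1$ let $\mc Z_i$ be the image of $\mc P^{-i}\to\mc P^{-i+1}$, with $\mc Z_{\ell+1}=0$. The kernel of our map is $H^0(\mc Z_1)$, and its cokernel embeds in $H^1(\mc Z_1)$. For $e\geq 0$ we have exact sequences
\[
 H^{e+i-1}(\mc P^{-i})\lra H^{e+i-1}(\mc Z_i)\lra H^{e+i}(\mc Z_{i+1}),\qquad 1\leq i\leq\ell.
\]
If $e+\ell-1<N$, then all the groups on the left vanish by \eqref{eq:kodaira}, and $H^e(\mc Z_1)$ embeds in $H^{e+\ell}(\mc Z_{\ell+1})=0$. Now take $e=0$ and $e=1$.
\end{proof}

\subsection{The Pl\"ucker relations}\label{subsec:plucker}

For a vector space $V$ and an integer $q\geq 1$, we define
\begin{gather*}
 \Pi_V\colon\bw^qV\oo\bw^qV\lra\bw^{q-1}V\oo\bw^{q+1}V,\\
 (v_1\wedge\cdots\wedge v_q)\oo\eta\longmapsto\sum_{i=1}^q(-1)^{i-1}(v_1\wedge\cdots\widehat{v_i}\cdots\wedge v_q)\oo(v_i\wedge\eta).
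\end{gather*}
The same formula defines a map $\Pi_{\mc V}$ for every vector bundle $\mc V$, and these maps commute with morphisms of vector bundles. We recall the classical criterion for decomposability, in a form that is valid over any field.

\begin{lemma}\label{lem:plucker}
A non-zero tensor $\Omega\in\bw^qV$ is a wedge product of $q$ vectors if and only if $\Pi_V(\Omega\oo\Omega)=0$.
\end{lemma}

\begin{proof}
If $\Omega=v_1\wedge\cdots\wedge v_q$, then $v_i\wedge\Omega=0$ for each $i$, so $\Pi_V(\Omega\oo\Omega)=0$.

For the converse, we pair the first tensor factor of $\Pi_V(\Omega\oo\Omega)$ with $\xi\in\bw^{q-1}V^\vee$. We obtain $v_\xi\wedge\Omega=0$, where $v_\xi\in V$ is the contraction of $\Omega$ with $\xi$. Choose a basis $e_1,e_2,\dots$ of $V$ such that $e_1\wedge\cdots\wedge e_q$ occurs in $\Omega$ with coefficient one. For $1\leq i\leq q$, let $v_i$ be the vector associated with $\xi=e_1^*\wedge\cdots\widehat{e_i^*}\cdots\wedge e_q^*$. It equals $\pm e_i$ modulo the span of the $e_j$ with $j>q$, so $v_1,\dots,v_q$ are linearly independent. Extend them to a basis of $V$. Since $v_i\wedge\Omega=0$ for all $i$, every monomial of $\Omega$ in this basis contains each of $v_1,\dots,v_q$. Hence $\Omega$ is a scalar multiple of their wedge product.
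\end{proof}

\section{A lifting theorem}\label{sec:lifting}

Throughout this section we fix an exact sequence of vector bundles \eqref{eq:steiner}, with $\mc A$ negative.

\subsection{Tensors of small degree are constant}\label{subsec:constant}

The surjection $B\oo\OO_X\to\mc Q$ induces, for all $a,b\geq 0$, a linear map
\[
 \rho_{a,b}\colon\bw^aB\oo\bw^bB\lra H^0\left(\bw^a\mc Q\oo\bw^b\mc Q\right).
\]

\begin{proposition}\label{prop:constant}
The map $\rho_{a,b}$ is injective if $a+b\leq N$, and it is bijective if $a+b\leq N-1$. Moreover,
\[
 H^0\left(\bw^a\mc Q\oo\OO(-t)\right)=0\quad\text{for }a\leq N-1\text{ and }t\geq 1.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:resolution}, the complexes $\mc W_a^\bullet$ and $\mc W_b^\bullet$ are resolutions of vector bundles by vector bundles. Their tensor product is therefore a resolution of $\bw^a\mc Q\oo\bw^b\mc Q$, and it is concentrated in degrees $-(a+b),\dots,0$. Its term in degree $0$ is $\bw^aB\oo\bw^bB\oo\OO_X$. Its term in degree $-i<0$ is a direct sum of copies of the bundles $D^{i'}\mc A\oo D^{i''}\mc A$ with $i'+i''=i$, so it is negative. The claims about $\rho_{a,b}$ now follow from Lemma~\ref{lem:window}.

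For the last claim, we apply Lemma~\ref{lem:window} to $\mc W_a^\bullet\oo\OO(-t)$. It shows that every section of $\bw^a\mc Q\oo\OO(-t)$ comes from $\bw^aB\oo H^0(\OO(-t))=0$.
\end{proof}

\subsection{Application to subsheaves}\label{subsec:subsheaves}

We use the surjectivity in Proposition~\ref{prop:constant} to lift a section, and the injectivity to lift its equations.

\begin{proposition}\label{prop:decomposable}
Suppose that $q\geq 1$ and $2q\leq N$. Let $\sigma$ be a non-zero section of $\bw^q\mc Q$ which is decomposable at the generic point of $X$. Then there are $b_1,\dots,b_q\in B$ such that
\[
 \sigma=\rho_{q,0}(b_1\wedge\cdots\wedge b_q).
\]
\end{proposition}

\begin{proof}
We have $q\leq N-1$, so Proposition~\ref{prop:constant} gives a non-zero $\Omega\in\bw^qB$ with $\rho_{q,0}(\Omega)=\sigma$. By Lemma~\ref{lem:plucker}, applied over the function field of $X$, the section $\Pi_{\mc Q}(\sigma\oo\sigma)$ vanishes at the generic point. It is a section of a vector bundle, so it is zero. Since $\Pi$ commutes with the map $B\oo\OO_X\to\mc Q$, we get
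\[
 \rho_{q-1,q+1}\bigl(\Pi_B(\Omega\oo\Omega)\bigr)=\Pi_{\mc Q}(\sigma\oo\sigma)=0.
\]
The map $\rho_{q-1,q+1}$ is injective by Proposition~\ref{prop:constant}, because $(q-1)+(q+1)\leq N$. Therefore $\Pi_B(\Omega\oo\Omega)=0$, and $\Omega$ is decomposable by Lemma~\ref{lem:plucker}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subsheaves}]
Put $t=c_1(\mc F)$. The map $\det(\mc F)\to\bw^q\mc Q$ is a non-zero section $\sigma$ of $\bw^q\mc Q\oo\OO(-t)$. If $q\leq N-1$, then Proposition~\ref{prop:constant} forces $t\leq 0$, which proves (a).

In the situation of (b) we have $t=0$, and at the generic point $\sigma$ is the wedge product of a basis of $\mc F$. Let $b_1,\dots,b_q$ be as in Proposition~\ref{prop:decomposable}, and let $B_0$ be their span. A non-zero decomposable tensor determines the span of its factors, so the images of $b_1,\dots,b_q$ form a basis of $\mc F$ at the generic point. The composition $B_0\oo\OO_X\to\mc Q\to\mc Q/\mc F$ is thus generically zero, and it vanishes because $\mc Q/\mc F$ is torsion-free.

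We obtain a map $B_0\oo\OO_X\to\mc F$ which is generically an isomorphism. Its determinant is a non-zero section of $\det(\mc F)=\OO_X$, so it vanishes nowhere. The map is therefore an isomorphism on the open set where $\mc F$ is locally free. The complement of this set has codimension at least two and both sheaves are reflexive, so the map is an isomorphism.
\end{proof}

\section{Stability of the cohomology of a monad}\label{sec:stability}

In Sections~\ref{subsec:sections} and~\ref{subsec:proof}, $E$ denotes the cohomology of a monad \eqref{eq:monad}, and we assume that $c_1(E)=0$ and $r=\rk(E)\geq 2$. We set $\mc Q=\coker(\alpha)$ and $\mc K=\ker(\beta)$, so that we have exact sequences of vector bundles
\begin{equation}\label{eq:display}
 0\lra E\lra\mc Q\lra\mc C\lra 0,\qquad 0\lra\mc A\lra\mc K\lra E\lra 0.
\end{equation}
The dual of \eqref{eq:monad} is again a monad of the form \eqref{eq:monad}. Its cohomology is $E^\vee$, and the cokernel of its first map is $\mc K^\vee$. Consequently Theorem~\ref{thm:subsheaves} applies to both $\mc Q$ and $\mc K^\vee$, and our hypotheses are symmetric in $E$ and $E^\vee$.

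\subsection{Bundles of small rank have no sections}\label{subsec:sections}

Proposition~\ref{prop:constant} gives $H^0(\mc Q)=B$, so the first sequence in \eqref{eq:display} identifies
\begin{equation}\label{eq:H0E}
 H^0(E)=\ker\left(B\overset{\beta}{\lra}H^0(\mc C)\right).
\end{equation}
The following argument is in the spirit of the lower bound on the rank in \cite{floystad}.

\begin{lemma}\label{lem:no-sections}
If $r\leq N-1$, then $H^0(E)=H^0(E^\vee)=0$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $E$. If $H^0(E)\neq 0$, then \eqref{eq:H0E} provides a vector $b\in B$ which defines a section of $\mc K$ with non-zero image in $E$. Write $\mc A=\mc A'\oplus\OO(-t)$ with $t\geq 1$. At the generic point $b$ does not lie in $\mc A$, so the map
\[
 (\alpha,b)\colon\mc A'\oplus\OO_X\lra\mc K
\]
is injective. Let $\mc G$ be its cokernel. By \eqref{eq:display} we have $\rk(\mc K)=\rk(\mc A)+r$ and $c_1(\mc K)=c_1(\mc A)$, hence
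\[
 \rk(\mc G)=r\qquad\text{and}\qquad c_1(\mc G)=c_1(\mc A)-c_1(\mc A')=-t.
\]
It follows that $\mc G^\vee\subset\mc K^\vee$ is a subsheaf of rank $r\leq N-1$ with $c_1(\mc G^\vee)\geq t>0$. This contradicts Theorem~\ref{thm:subsheaves}(a).
\end{proof}

\subsection{Destabilizing subsheaves give sections}\label{subsec:proof}

We can now deduce the main results.

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
We begin with (b). A non-zero section of $E$ spans a subsheaf of rank one with $c_1=0$. A non-zero section of $E^\vee$ is a map $E\to\OO_X$, whose kernel has rank $r-1$ and $c_1\geq 0$. In either case $E$ is not stable.

Conversely, suppose that $E$ is not stable, and choose a saturated subsheaf $\mc F\subset E$ of rank $q$ with $0<q<r$ and $c_1(\mc F)\geq 0$. Its annihilator $(E/\mc F)^\vee$ is a saturated subsheaf of $E^\vee$ of rank $r-q$, and
\[
 c_1\bigl((E/\mc F)^\vee\bigr)=-c_1(E/\mc F)=c_1(\mc F)\geq 0.
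\]
After replacing $E$ by $E^\vee$ if necessary, we may therefore assume that
\[
 q\leq\lfloor r/2\rfloor\leq\lfloor N/2\rfloor.
\]
The quotient $\mc Q/\mc F$ is an extension of $\mc C$ by $E/\mc F$, so $\mc F$ is also saturated in $\mc Q$. Theorem~\ref{thm:subsheaves}(a) shows that $c_1(\mc F)=0$, and Theorem~\ref{thm:subsheaves}(b) then shows that $\mc F\cong\OO_X^{\oplus q}$. Hence $H^0(E)\neq 0$, which completes the proof of (b).

If $r\leq N-1$, then (b) applies, and the required vanishing holds by Lemma~\ref{lem:no-sections}. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The monad \eqref{eq:instanton} has the form \eqref{eq:monad} on the cyclic variety $\PP^{2n+1}$. Its cohomology has $c_1=0$ and rank $2n=N-1$, so Theorem~\ref{thm:cyclic}(a) applies.
\end{proof}

\subsection{Pullbacks and restrictions}\label{subsec:restrictions}

The maps in a monad have constant rank, so the formation of its cohomology commutes with arbitrary pullback.

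\begin{proof}[Proof of Theorem~\ref{thm:restriction}]
In (a), the line bundle $f^*\OO(1)$ is ample, so it equals $\OO_Y(t)$ for some $t\geq 1$. The pullback of \eqref{eq:instanton} is then a monad \eqref{eq:monad} on $Y$. Its cohomology $f^*E$ has $c_1=0$ and rank $\dim(Y)-1$, so it is stable by Theorem~\ref{thm:cyclic}(a). In characteristic $p$, the $e$-th Frobenius pullback of $E$ is the cohomology of the monad
\[
 0\lra\OO(-p^e)^{\oplus k}\lra\OO^{\oplus(2n+2k)}\lra\OO(p^e)^{\oplus k}\lra 0
\]
obtained by raising the entries of $\alpha$ and $\beta$ to the power $p^e$. The same theorem applies to it.

In (b), the hypersurface $Y$ is cyclic of dimension $2n=\rk(E)$. Since $Y$ is not a hyperplane, the restriction $H^0(\PP^{2n+1},\OO(1))\to H^0(Y,\OO_Y(1))$ is injective. Comparing \eqref{eq:H0E} on $\PP^{2n+1}$ and on $Y$, we get $H^0(E|_Y)=H^0(E)$, which is zero by Lemma~\ref{lem:no-sections}. The same holds for $E^\vee$, and we conclude by Theorem~\ref{thm:cyclic}(b).

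Part (c) is Theorem~\ref{thm:cyclic}(b) for $X=H\cong\PP^{2n}$.
\end{proof}

\subsection{Examples}\label{subsec:examples}

We end by testing the hypotheses on the \defi{null correlation bundle} $\mc N$, which is the instanton bundle of charge one on $\PP^N$, $N=2n+1$. Here \eqref{eq:steiner} is the Euler sequence, so $\mc Q=T_{\PP^N}(-1)$, and $\beta$ is given by a symplectic form on $B$.

The bundle $\mc Q$ itself has rank $N$ and $c_1=1$, so the bound in Theorem~\ref{thm:subsheaves}(a) is sharp. On $\PP^3$, the subbundle $\mc N\subset\mc Q$ has rank two and $c_1=0$, and it is not trivial. Thus the condition $2q\leq N$ in Theorem~\ref{thm:subsheaves}(b) cannot be replaced in general by $2q\leq N+1$. In this example $\det(\mc N)$ lifts to a tensor $\Omega\in\bw^2B$ of rank four. Its Pl\"ucker relations hold in $\mc Q$, which has rank three, but they fail in $B$.

The map $\beta$ identifies $B$ with $H^0(\PP^N,\OO(1))$. It follows from \eqref{eq:H0E} that $h^0(\mc N|_H)=1$ for every hyperplane $H$, so $\mc N|_H$ is never stable. Hence Theorem~\ref{thm:cyclic}(a) does not extend to bundles whose rank equals the dimension of $X$, and hyperplanes must be excluded from Theorem~\ref{thm:restriction}(b).

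Finally, $\mc N\oplus\mc N$ is the cohomology of a linear monad, it has rank $2N-2$, and neither it nor its dual has a non-zero section. It is not stable, so on $\PP^3$ the bound $r\leq 3$ in Theorem~\ref{thm:cyclic}(b) is optimal.

\begin{remark}
For odd $N\geq 5$, our argument does not decide whether Theorem~\ref{thm:cyclic}(b) remains true on $\PP^N$ in the range $N<r<2N-2$. By the proof in Section~\ref{subsec:proof}, this would follow if Theorem~\ref{thm:subsheaves}(b) held for all $q\leq N-2$. In that range the section $\sigma$ still lifts to a constant tensor, but Proposition~\ref{prop:constant} no longer lifts its Pl\"ucker relations once $2q>N$.
\end{remark}

\end{document}
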